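\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[numbers]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\SVS}{\mathrm{SVS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Every superharmonic prior improves confidence and prediction regions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Superharmonic priors are known to improve point estimation and density prediction for a normal mean.
We prove that the same condition improves confidence and prediction regions, in finite samples and at every level.
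Under any superharmonic prior, the Cram\'er transform of the posterior, evaluated at the true mean, is stochastically no larger than half a chi-squared variable.
Its level sets are therefore convex confidence regions.
For a nonconstant prior they have higher coverage than the usual ball at every parameter value, and smaller mean width and volume at every observation.
They contain the Bayes-optimal regions with exact coverage, which thus dominate the usual ball as well.
No symmetry of the prior is needed, and among smooth priors the condition is necessary for the coverage guarantee.
For prediction, we also strengthen Kullback--Leibler dominance to stochastic dominance of the logarithmic score.
For a mean matrix, the singular value shrinkage prior reduces the volume exponentially at all low-rank matrices, however large their nonzero singular values are.
\end{abstract}

\section{Introduction}
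Let $X\sim{\rm N}_d(\theta,I_d)$ with $d\ge3$, and write $\phi$ and $\gamma$ for the standard normal density and measure on $\R^d$.
Our main example is an $n\times p$ matrix $Y$ with independent entries $Y_{ij}\sim{\rm N}(M_{ij},1)$, so that $d=np$.
Multivariate linear regression with known error covariance takes this form once the least squares estimator is standardized, and standardization preserves the rank of the coefficient matrix.

Fix $0<\alpha<1$ and let $r^2$ be the upper $\alpha$ point of $\chi^2_d$.
The usual confidence region is the ball $B(x,r)$ with centre $x$ and radius $r$.
A region $C$ dominates it if
\begin{equation}\label{dom}
\pr_\theta\{\theta\in C(X)\}\ge1-\alpha\quad\text{for all }\theta,\qquad
\vol\,C(x)\le\vol\,B(x,r)\quad\text{for all }x,
\end{equation}
and one of these inequalities is strict on a set of positive measure.
We use the same criterion for regions that predict a future observation.

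In point estimation and density prediction, a single condition on the prior certifies improvement.
If the prior is superharmonic, then the Bayes estimator is minimax \citep{Stein74}, and so is the Bayesian predictive density \citep{Komaki01,George06}.
This allows a prior to be tailored to the structure expected in the problem.
For example, George \cite{George86} shrinks towards several targets at once, and Matsuda and Komaki \cite{MK} shrink towards the matrices of low rank.

For regions, no such condition appears to be known.
The problem \eqref{dom} was raised by Stein \cite{Stein62}, and solutions were shown to exist by Brown \cite{Brown66} and Joshi \cite{Joshi}.
Hwang and Casella \cite{HC82} proved dominance for certain recentred balls, whose volume is unchanged.
Reducing the volume has been harder.
Faith \cite{Faith} proved dominance of particular Bayesian regions for $d=3$ and $5$, and Shinozaki \cite{Shinozaki} obtained a smaller region by deforming the ball.
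The coverage of the regions in \cite{Berger,CH83,Samworth} is supported partly by numerical evidence.
Tseng and Brown \cite{TB} constructed regions with exact coverage, and verified their smaller volume by combining analysis with computation.
These regions shrink towards a point or a linear subspace, and each has needed its own argument; see the survey \cite{CH12}.

There is also a general construction, due to Pratt \cite{Pratt}, of the region that minimizes prior expected volume subject to frequentist coverage.
It was developed in \cite{BCH,YuHoff} and extended to prediction by Hoff \cite{Hoff}.
It can be much larger than the usual region when the data conflict with the prior.
Cortinovis and Caron \cite{CC} showed that it contains the posterior mean and that, for $d=1$, heavy-tailed priors keep its length bounded.

In this paper we show that superharmonicity is the missing condition.
Every nonconstant superharmonic prior gives an explicit convex region satisfying both inequalities in \eqref{dom} strictly, for all $\alpha$ and all $d\ge3$.
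The Pratt region of the same prior lies inside it, and so has exact coverage and uniformly smaller volume.
Both results carry over to prediction with general known covariance matrices.
Thus one prior can be used for the estimate, the predictive density and the region, with a finite-sample guarantee for each.

The generality matters for matrices.
A region that shrinks towards a point gains little at a low-rank matrix of large norm.
With the prior of \cite{MK}, our region gains uniformly over all matrices of a given rank, and it is never larger than the usual ball.

\section{Regions based on superharmonic priors}
\subsection{Superharmonic priors}
By a superharmonic prior we mean a lower semicontinuous function $\pi:\R^d\to[0,\infty]$, not identically $0$ or $\infty$, whose mean over any sphere is at most its value at the centre \citep{Helms}.
Examples are the Stein prior $|\theta|^{2-d}$, its mixtures over different centres, and the singular value shrinkage prior \citep{MK}
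\[
\pi_{\SVS}(M)=\det(M^\top M)^{-(n-p-1)/2},\qquad n\ge p+2 .
\]
The marginal of $\pi$ is the convolution $m=\phi*\pi$. Put
\begin{equation}\label{Phi}
\ell(x)=\log m(x),\qquad \Phi(x)=\ell(x)+|x|^2/2 .
\end{equation}
The posterior cumulant generating function is $u\mapsto\Phi(x+u)-\Phi(x)$, so the posterior mean is $\nabla\Phi(x)$.

\begin{lemma}\label{basic}
Let $\pi$ be a nonconstant superharmonic prior.
Then $m$ is smooth, $0<m\le\pi$, $\Delta m<0$ and $\nabla^2\Phi\succ0$.
Moreover, $|\nabla\ell|^2\le d$ and $\nabla^2\ell$ is bounded.
\end{lemma}

Proofs not given in the text are in the Appendix.

To cover some estimators that are not Bayes, we call $m$ a \emph{superharmonic pseudo-marginal} if it is positive, continuous and superharmonic, and $\Phi$ in \eqref{Phi} is convex.
The marginal of a superharmonic prior is of this type.

\subsection{Definition and a stochastic inequality}
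For a superharmonic pseudo-marginal, define
\begin{equation}\label{J}
J(x,\theta)=\sup_{u\in\R^d}\{\ip u\theta-\Phi(x+u)+\Phi(x)\},\qquad
K(x)=\{\theta: J(x,\theta)\le r^2/2\}.
\end{equation}
When $m$ is a marginal, $J(x,\cdot)$ is the Cram\'er transform of the posterior.
The set $K(x)$ is compact and convex.
It contains every subgradient of $\Phi$ at $x$, in particular the posterior mean.
The uniform prior gives $J(x,\theta)=|x-\theta|^2/2$ and $K(x)=B(x,r)$.
Completing the square shows that
\begin{equation}\label{T}
J(\theta+z,\theta)=T(z)-\inf T,\qquad T(z)=\ell(\theta+z)+|z|^2/2 .
\end{equation}
The following inequality is the basis of the paper.

\begin{theorem}\label{main}
For every superharmonic pseudo-marginal, every $\theta$ and every $s>0$,
\begin{equation}\label{stoch}
\pr_\theta\{J(X,\theta)\le s\}\ge\pr(\chi^2_d\le2s).
\end{equation}
The inequality is strict if $m$ is the marginal of a nonconstant superharmonic prior.
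\end{theorem}

The weaker statement $E_\theta J(X,\theta)\le d/2$ follows from the log-Harnack inequality of Wang \cite{Wang}, but regions require a comparison at every quantile.
We obtain it by the level set method of Talenti \cite{Talenti}.
The Gaussian isoperimetric inequality is not sharp enough for this, because its extremal sets are half-spaces whereas \eqref{stoch} is tight for balls.
We use instead an inequality that involves the second moment. Let
\[
P(D)=\int_{\partial D}\phi\dd S,\qquad A(D)=\int_D(d-|z|^2)\dd\gamma(z),\qquad B_\rho=B(0,\rho).
\]

\begin{lemma}\label{iso}
Let $D$ be a bounded open convex set with smooth boundary, and let $\gamma(D)=\gamma(B_\rho)$. Then
\[
2P(D)\ge P(B_\rho)+A(D)/\rho .
\]
\end{lemma}

Our proof is a heat flow argument in the spirit of Bakry and Ledoux \cite{BL} and Borell \cite{Borell}.
It is also related to the comparison of isoperimetric profiles through translations by Milman and Neeman \cite{MN}.

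Superharmonicity is invariant under scaling, so Theorem \ref{main} holds for every noise variance.
In this form it has a converse.

\begin{proposition}\label{converse}
Suppose that $\log\pi$ has bounded continuous derivatives of orders one and two.
Let $J_v(x,\cdot)$ be the Cram\'er transform of the posterior in the model $X\sim{\rm N}_d(\theta,vI_d)$.
Then $J_v$ satisfies \eqref{stoch} for all $v$, $\theta$ and $s$ if and only if $\pi$ is superharmonic.
\end{proposition}

\subsection{Dominance over the usual region}
The mean width $\omega(K)$ of a compact convex set is the length of its projection on a line, averaged over all directions.
Urysohn's inequality \citep{Schneider} states that $\vol\,K\le\{\omega(K)/2\}^d\,\vol\,B_1$.

\begin{theorem}\label{dominance}
For every superharmonic pseudo-marginal and all $\alpha$, $\theta$ and $x$,
\[
\pr_\theta\{\theta\in K(X)\}\ge1-\alpha,\qquad \omega\{K(x)\}\le2r,\qquad \vol\,K(x)\le\vol\,B(x,r).
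\]
The last two inequalities are strict unless $m$ is constant on $B(x,r)$.
All three are strict if $m$ is the marginal of a nonconstant superharmonic prior.
\end{theorem}

\begin{proof}
The coverage is given by Theorem \ref{main}.
By \eqref{J}, every $\theta\in K(x)$ satisfies
\begin{equation}\label{support}
\ip u{\theta-x}\le\frac{r^2+|u|^2}2+\ell(x+u)-\ell(x)\qquad(u\in\R^d).
\end{equation}
Maximize over $\theta$, and then average over $u$ uniform on the sphere of radius $r$.
Jensen's inequality and superharmonicity give
\[
\tfrac12r\,\omega\{K(x)\}\le r^2+E\ell(x+u)-\ell(x)\le r^2+\log\{Em(x+u)/m(x)\}\le r^2 .
\]
Equality forces $m=m(x)$ on the sphere, and hence on the ball by the minimum principle.
This is impossible if $\Delta m<0$.
Urysohn's inequality gives the assertions about volume.
\end{proof}

In other words, the posterior Chernoff bounds \eqref{support} are simultaneous frequentist confidence bounds for all linear functionals.
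For every data set, the intervals obtained with $|u|=r$ are on average shorter than Scheff\'e's.

The excess coverage can be exchanged for a further reduction in size.
Let $m$ be the marginal of a nonconstant superharmonic prior.
Then $T$ in \eqref{T} is strictly convex and tends to infinity, so $J(X,\theta)$ has a continuous, strictly increasing distribution function on $[0,\infty)$.
Let $q(\theta)$ be its $1-\alpha$ quantile, and put
\[
C_\pi(x)=\{\theta:J(x,\theta)\le q(\theta)\}.
\]
By \eqref{T}, the acceptance region for $\theta$ is a sublevel set of $m(x)/\phi(x-\theta)$.
By the Neyman--Pearson lemma, it minimizes $\int_Gm$ over the sets $G$ with $\pr_\theta(X\in G)\ge1-\alpha$.
The integral over $\theta$ of this criterion is the expected volume integrated against $\pi$.
Thus $C_\pi$ is Pratt's Bayes-optimal region.
Theorem \ref{main} gives $q(\theta)<r^2/2$, and we obtain the following result.

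\begin{theorem}\label{exact}
For every nonconstant superharmonic prior and every $\alpha$, the Bayes-optimal region $C_\pi$ has coverage exactly $1-\alpha$ at every $\theta$.
For every $x$, it satisfies $C_\pi(x)\subset K(x)$ and hence $\vol\,C_\pi(x)<\vol\,B(x,r)$.
\end{theorem}

\subsection{Singular value shrinkage regions}
We turn to the matrix model, with $c=n-p-1\ge1$.
The next lemma is essentially contained in \cite{MK,MS}; we include a short proof.

\begin{lemma}\label{column}
For every positive definite $\Lambda$, the function $\det(Y^\top Y+\Lambda)^{-c/2}$ is superharmonic in each column of $Y$.
\end{lemma}

Letting $\Lambda=\varepsilon I_p$ decrease to zero, we see that $\pi_{\SVS}$ and its marginal $m_{\SVS}$ satisfy the mean value inequality in each column.
Theorems \ref{dominance} and \ref{exact} apply to this prior, and \cite{MK} expresses $m_{\SVS}$ by a hypergeometric function of matrix argument.
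More is true: for every $Y$ and every unit vector $a\in\R^p$, the set $\{Ma:M\in K(Y)\}\subset\R^n$ has mean width at most $2r$.
Indeed, by orthogonal invariance we may take $a$ to be a coordinate vector, and then average \eqref{support} over a sphere in that column.

There is also an elementary version, which requires only singular values $\sigma_1,\ldots,\sigma_p$.
For $\sigma,\tau\ge0$ let
\[
g(\sigma)=\begin{cases}0,&\sigma^2\le c,\\ \{\sigma^2-c-c\log(\sigma^2/c)\}/2,&\sigma^2>c,\end{cases}
\qquad g^*(\tau)=\tau\hat\tau-g(\hat\tau),\quad \hat\tau=\frac{\tau+(\tau^2+4c)^{1/2}}2 .
\]

\begin{theorem}\label{EM}
For every $\alpha$, the convex region
\[
\Big\{M:\ \sum_{i=1}^pg\{\sigma_i(Y)\}+\sum_{i=1}^pg^*\{\sigma_i(M)\}-\tr(M^\top Y)\le r^2/2\Big\}
\]
has coverage at least $1-\alpha$ at every $M$, and has strictly smaller mean width and volume than the usual ball at every $Y$.
It contains the positive-part version of the Efron--Morris estimator {\rm\citep{EM}}, which replaces each singular value $\sigma_i$ of $Y$ by $(\sigma_i-c/\sigma_i)_+$.
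\end{theorem}

\subsection{Prediction with general covariance matrices}
Let $X\sim{\rm N}_d(\theta,\Sigma)$ and $\widetilde X\sim{\rm N}_d(\theta,\widetilde\Sigma)$ be independent, with known positive definite covariance matrices.
Let $\hat p_\pi(\tilde x\mid x)$ be the Bayesian predictive density, and let $\hat p_{\rm I}$ be the one for the uniform prior.
The usual prediction region is the ellipsoid
\begin{equation}\label{ellipsoid}
\{\tilde x:(\tilde x-x)^\top(\Sigma+\widetilde\Sigma)^{-1}(\tilde x-x)\le r^2\}.
\end{equation}
Put $\Gamma=\Sigma(\Sigma+\widetilde\Sigma)^{-1}\Sigma$.

\begin{theorem}\label{prediction}
Suppose that $\theta\mapsto\pi(\Gamma^{1/2}\theta)$ is a nonconstant superharmonic prior.
\begin{enumerate}[\rm(i)]
\item The convex set on which the Cram\'er transform of $\hat p_\pi(\cdot\mid X)$ is at most $r^2/2$ contains $\widetilde X$ with probability greater than $1-\alpha$, for every $\theta$.
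Its volume is less than that of \eqref{ellipsoid} for every value of $X$.
\item This set contains the Bayes-optimal prediction region of {\rm\cite{Hoff}}, whose coverage is exactly $1-\alpha$.
\item For every $\theta$ and every $s>0$,
\[
\pr_\theta\{\hat p_\pi(\widetilde X\mid X)\ge s\}\ge\pr_\theta\{\hat p_{\rm I}(\widetilde X\mid X)\ge s\}.
\]
\end{enumerate}
\end{theorem}

The hypothesis is the one used for Kullback--Leibler dominance in \cite{Kobayashi,MK}.
Part (iii) implies that the Kullback--Leibler risk of $\hat p_\pi$ is at most that of $\hat p_{\rm I}$, and it gives the same comparison for every increasing function of the logarithmic score.
If $\Sigma$ and $\widetilde\Sigma$ are multiples of the identity, any nonconstant superharmonic prior qualifies.
In the matrix model with independent rows, $\pi_{\SVS}$ qualifies for arbitrary observed and future $p\times p$ covariance matrices, because $\pi_{\SVS}(MG)=|\det G|^{-c}\pi_{\SVS}(M)$ for nonsingular $G$.

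\subsection{Unknown variance}
Let $X\sim{\rm N}_d(\theta,\sigma^2I_d)$ and $S\sim\sigma^2\chi^2_\nu$ be independent, with $\sigma$ unknown.
The usual ball has squared radius $r_S^2=dF_{d,\nu,\alpha}S/\nu$, where $F_{d,\nu,\alpha}$ is the upper $\alpha$ point of the $F$ distribution.
Suppose that a positive lower bound for $\sigma$ is available, and rescale it to one.

\begin{proposition}
For every superharmonic pseudo-marginal, $\{\theta:J(X,\theta)\le r_S^2/2\}$ has coverage at least $1-\alpha$ for all $\theta$ and all $\sigma\ge1$.
Its mean width and volume never exceed those of $B(X,r_S)$.
\end{proposition}

\begin{proof}
Since $\sigma\ge1$, the function $x\mapsto m(\sigma x)^{1/\sigma^2}$ is again a superharmonic pseudo-marginal.
Its transform \eqref{J} at $(x/\sigma,\theta/\sigma)$ is $J(x,\theta)/\sigma^2$.
Apply Theorem \ref{main} conditionally on $S$.
The size is bounded by Theorem \ref{dominance} with $r=r_S$.
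\end{proof}

We have not proved a corresponding result without a lower bound on $\sigma$.

\section{Size of the improvement}
The following bound shows how much the singular value shrinkage prior gains at low rank.
It does not depend on the nonzero singular values of $M$.

\begin{theorem}\label{lowrank}
Let $K$ be based on $\pi_{\SVS}$, and let $M$ have rank at most $k\le p$. Put $d=np$, $\tau=r^2/d$ and
\[
\eta=\Big(1-\frac kp\Big)\bigg\{1-\Big(\frac{p+1}n\Big)^{1/2}\bigg\}\frac{\log(1+\tau)}{2\tau}.
\]
Then $E_M[\omega\{K(Y)\}/(2r)]\le(1+1/d)^{1/2}(1-\eta)$, and for every $\varepsilon>0$,
\[
\pr_M\big[\omega\{K(Y)\}/(2r)>(1+1/d)^{1/2}(1-\eta+\varepsilon)\big]\le\exp(-\varepsilon^2\tau^2d/8).
\]
\end{theorem}

For $\alpha=0.05$, $p=10$ and $k=2$, the bound on the expected width ratio is below $0.94$ when $n=20$ and below $0.82$ when $n=100$.
For fixed $\alpha$, it tends to $1-(\log2)/2\approx0.65$ as $k/p\to0$ and $p/n\to0$.

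The volume ratio is at most one, and at most the $d$th power of the width ratio.
Hence the expected volume ratios of $K$ and $C_\pi$ decay exponentially in $np$ whenever $k/p$ and $(p+1)/n$ stay bounded away from one.
No region can achieve a faster than exponential decay.
Indeed, for $\alpha\le1/2$, the Neyman--Pearson argument of \cite{Pratt,BCH} bounds the expected volume of any $1-\alpha$ region, at any parameter value, from below by
\[
\int_{\R^d}\pr(N\ge|\theta|)\dd\theta=E(N_+^d)\,\vol\,B_1=\{e^{-1/2}+o(1)\}^d\,\vol\,B_r ,
\]
where $N\sim{\rm N}(0,1)$ and $e^{-1/2}\approx0.61$.

\section*{Appendix}
\subsection*{Proof of Lemma \ref{basic}}
The prior is locally integrable and positive, and its spherical means about the origin are nonincreasing in the radius \citep{Helms}.
It is therefore a tempered distribution, and $m$ is smooth and positive.
The mean value inequality gives $m\le\pi$.
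The distribution $-\Delta\pi$ is a nonnegative measure, and it is nonzero because nonnegative harmonic functions on $\R^d$ are constant.
Hence $-\Delta m=\phi*(-\Delta\pi)>0$.
The matrix $\nabla^2\Phi=I_d+\nabla^2\ell$ is the posterior covariance, so it is positive definite.
Together with $\Delta\ell+|\nabla\ell|^2=\Delta m/m<0$, this gives $|\nabla\ell|^2<d$ and places the eigenvalues of $\nabla^2\ell$ in $(-1,d-1)$.

\subsection*{Proof of Theorem \ref{main}}
By the minimum principle, $m(x)$ is at least a positive multiple of $|x|^{2-d}$ for $|x|\ge1$.
Thus $T$ in \eqref{T} tends to infinity.

Suppose first that $m$ is smooth and $\nabla^2\Phi\succ0$.
For $s>0$, the set $D_s=\{T<\min T+s\}$ is bounded and convex, and $\nabla T\neq0$ on its boundary.
Let $\mathbf n=\nabla T/|\nabla T|$ be the outward normal.
On $\partial D_s$, the function $m(\theta+z)=\exp\{T(z)-|z|^2/2\}$ is a constant multiple of $\phi(z)$, and its normal derivative is the same multiple of $(|\nabla T|-\ip z{\mathbf n})\phi$.
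Since $\Delta m\le0$ and $\mathrm{div}(z\phi)=(d-|z|^2)\phi$, the divergence theorem gives
\begin{equation}\label{flux}
0<\int_{\partial D_s}|\nabla T|\,\phi\dd S\le\int_{\partial D_s}\ip z{\mathbf n}\phi\dd S=A(D_s).
\end{equation}
Define $\rho=\rho(s)$ by $\gamma(B_\rho)=\gamma(D_s)$.
By the coarea formula, the Cauchy--Schwarz inequality and \eqref{flux},
\[
P(B_\rho)\,\rho'(s)=\frac{\mathrm d}{\mathrm ds}\gamma(D_s)=\int_{\partial D_s}\frac{\phi}{|\nabla T|}\dd S\ge\frac{P(D_s)^2}{A(D_s)} .
\]
Lemma \ref{iso} and the arithmetic--geometric mean inequality give $P(D_s)^2\ge P(B_\rho)A(D_s)/\rho$.
Therefore $\rho\rho'\ge1$, and so $\rho(s)^2\ge2s$.
By \eqref{T}, this is \eqref{stoch}.
If $\Delta m<0$, the second inequality in \eqref{flux} is strict for every $s$, and then $\rho(s)^2>2s$.

In the general case, let $\ell_\varepsilon=(1-\varepsilon)\,j_\varepsilon*\ell$, where $0<\varepsilon<1$ and $j_\varepsilon$ is a smooth symmetric probability density supported in $B_\varepsilon$.
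The function $\exp(j_\varepsilon*\ell)$ is a geometric mean of translates of $m$, so it is superharmonic by H\"older's inequality.
Its power $\exp\ell_\varepsilon$ is superharmonic by Jensen's inequality.
Up to a constant, $\ell_\varepsilon(x)+|x|^2/2$ equals $(1-\varepsilon)(j_\varepsilon*\Phi)(x)+\varepsilon|x|^2/2$, which has positive definite Hessian.
Thus the first case applies to $\exp\ell_\varepsilon$.
The corresponding convex functions $T_\varepsilon$ converge locally uniformly to $T$ as $\varepsilon\to0$.
As $T$ tends to infinity, $\min T_\varepsilon\to\min T$.
Consequently,
\[
\gamma(T-\min T\le s)\ge\limsup_{\varepsilon\to0}\gamma(T_\varepsilon-\min T_\varepsilon\le s)\ge\pr(\chi_d^2\le2s).
\]

\subsection*{Proof of Lemma \ref{iso}}
We may assume that $D$ is not a ball, since a ball can be approximated by ellipsoids.
Below, $C$ denotes constants depending only on $d$, and $\varphi$ is the ${\rm N}(0,1)$ density.

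\medskip\noindent\emph{Step 1: comparison sets.}
For $0<v<1$, let $1/\{2\kappa_0(v)\}$ be the radius of the centred ball of measure $v$.
For $0<\kappa\le\kappa_0(v)$, let $Q(\kappa,v)$ be the ball of measure $v$ with radius $R=1/(2\kappa)$ and centre $\zeta e_1$, where $\zeta\ge0$ and $e_1$ is the first coordinate vector.
The measure of such a ball has negative derivative in $\zeta>0$.
Hence $\zeta$ is unique and continuous in $(\kappa,v)$, and for $\kappa<\kappa_0(v)$ it is positive and smooth, with $\partial\zeta/\partial v<0$.
Let $Q(0,v)$ be the half-space $\{z_1>a\}$ of measure $v$.
The indicators of the balls converge almost everywhere to that of this half-space as $(\kappa,v')\to(0,v)$.

For a ball $Q$ with centre $\zeta e_1$, the divergence theorem gives
\[
P(Q)=\int_Qg_\zeta\dd\gamma,\qquad g_\zeta(z)=\frac{d-1-\ip z{z-\zeta e_1}}{|z-\zeta e_1|},\qquad\int_{\R^d}g_\zeta\dd\gamma=0 .
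\]
Since $d\ge3$, the functions $g_\zeta$ are bounded in $L^2(\gamma)$, and they converge there to $z_1$ as $\zeta\to\infty$.
It follows that $P\{Q(\kappa,v)\}$ is jointly continuous for $0\le\kappa\le\kappa_0(v)$ and, by the Cauchy--Schwarz inequality, that
\begin{equation}\label{Pbound}
P\{Q(\kappa,v)\}\le C\min(v,1-v)^{1/2}.
\end{equation}

Put $\psi(\kappa,v)=P(Q)-\kappa A(Q)$, where $Q=Q(\kappa,v)$.
If the boundary of a ball moves with normal velocity $\xi$, then
\[
\dot P=\int_{\partial Q}\Big(\frac{d-1}R-\ip z{\mathbf n}\Big)\xi\phi\dd S,\qquad
\dot A=\int_{\partial Q}(d-|z|^2)\xi\phi\dd S,\qquad
\dot v=\int_{\partial Q}\xi\phi\dd S .
\]
On $\partial Q$ we have $\ip z{\mathbf n}=\kappa(|z|^2+R^2-\zeta^2)$, so $\dot P-\kappa\dot A=\kappa(d-2+\zeta^2-R^2)\dot v$.
Thus, for $0<\kappa<\kappa_0(v)$,
\begin{equation}\label{psi}
\psi_\kappa=-A(Q),\qquad\psi_v=\kappa(d-2+\zeta^2-R^2),\qquad\psi_{vv}<0 .
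\end{equation}
Also, $\psi(0,v)=\varphi(a)$ is smooth, with $\psi_{vv}(0,v)=-1/\varphi(a)<0$.

\medskip\noindent\emph{Step 2: selecting a comparison set.}
Let $G$ be a measurable set with $\gamma(G)=v\in(0,1)$, and let $b(G)=\int_Gz\dd\gamma$.
Up to null sets, the following three facts hold.
\begin{enumerate}[(a)]
\item $A(G)<A[Q\{\kappa_0(v),v\}]$ unless $G$ is a centred ball.
\item $|b(G)|\le|b\{Q(0,v)\}|$, with equality only if $G$ is a half-space.
\item If $0<\kappa<\kappa_0(v)$ and $A(G)=A\{Q(\kappa,v)\}$, then $|b(G)|\le|b\{Q(\kappa,v)\}|$.
\end{enumerate}
Facts (a) and (b) are instances of the Neyman--Pearson lemma.
For (c), rotate $G$ so that $b(G)=|b(G)|e_1$.
The sets $G$ and $Q$ have the same measure and second moment, so
\[
0\le\int(1_Q-1_G)(R^2-|z-\zeta e_1|^2)\dd\gamma=2\zeta\{\ip{b(Q)}{e_1}-|b(G)|\}.
\]

Define
\[
\Psi(G)=\max_{0\le\kappa\le\kappa_0(v)}\{\psi(\kappa,v)+\kappa A(G)\},
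\]
a continuous function of $\gamma(G)$ and $A(G)$.
Since $A(B_\rho)=\rho P(B_\rho)$, the choice $\kappa=\kappa_0$ gives $2\Psi(D)\ge P(B_\rho)+A(D)/\rho$.
It therefore suffices to prove that $\Psi(D)\le P(D)$.

Suppose that $G$ is not a centred ball.
By \eqref{psi}, the function being maximized has derivative $A(G)-A\{Q(\kappa,v)\}$, which is negative near $\kappa_0$ by (a).
Hence a maximizer $\kappa$ is either zero or an interior stationary point.
In both cases, (b) and (c) show that $Q=Q(\kappa,v)$ satisfies
\begin{equation}\label{match}
\kappa<\kappa_0(v),\qquad\kappa A(G)=\kappa A(Q),\qquad|b(G)|\le|b(Q)|,\qquad\Psi(G)=P(Q).
\end{equation}
If $G$ is a half-space, then \eqref{match} and (b) force $\kappa=0$, so that $\Psi(G)=P(G)$.

\medskip\noindent\emph{Step 3: a maximum principle.}
For $t>0$ and $x\in\R^d$, put $D_{t,x}=t^{-1/2}(D-x)$ and
\[
f(t,x)=\gamma(D_{t,x}),\qquad u(t,x)=t^{-1/2}\Psi(D_{t,x}).
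\]
Let $\mathcal H=\partial_t-\Delta/2$, and let $\phi_t$ be the ${\rm N}_d(0,tI_d)$ density.
Since $f=\phi_t*1_D$,
\begin{equation}\label{heat}
\mathcal Hf=0,\qquad\nabla f=t^{-1/2}b(D_{t,x}),\qquad\Delta f=-t^{-1}A(D_{t,x}).
\end{equation}
We claim that every point $(t_1,x_1)$ has a neighbourhood carrying a smooth function $\tilde u\le u$ with $\tilde u=u$ and $\mathcal H\tilde u\le0$ at $(t_1,x_1)$.

Take $\kappa$ and $Q$ as in \eqref{match} for $G=D_{t_1,x_1}$, and put
\[
\beta=\kappa t_1^{-1/2},\qquad h(t,v)=t^{-1/2}\psi(\beta t^{1/2},v),\qquad\tilde u=h(t,f)-\beta t\Delta f .
\]
Near $(t_1,x_1)$ we have $\beta t^{1/2}<\kappa_0(f)$.
There $\tilde u$ is smooth and $\tilde u\le u$ by the definition of $\Psi$, with equality at $(t_1,x_1)$.
By \eqref{heat},
\begin{equation}\label{H1}
\mathcal H\tilde u=h_t(t,f)-\tfrac12h_{vv}(t,f)|\nabla f|^2-\beta\Delta f .
\end{equation}
Now repeat this calculation with $D$ replaced by $L=x_1+t_1^{1/2}Q$, and $f$ by $F(t,x)=\gamma(L_{t,x})$.
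The set $L_{t,x}$ is a rotation of $Q(\beta t^{1/2},F)$, so
\[
h(t,F)-\beta t\Delta F=t^{-1/2}P(L_{t,x})=\int_{\partial L}\phi_t(y-x)\dd S(y).
\]
The last expression solves the heat equation. Hence, near $(t_1,x_1)$,
\begin{equation}\label{H2}
0=h_t(t,F)-\tfrac12h_{vv}(t,F)|\nabla F|^2-\beta\Delta F .
\end{equation}
At $(t_1,x_1)$, \eqref{match} and \eqref{heat} give $f=F$, $\beta\Delta f=\beta\Delta F$ and $|\nabla f|\le|\nabla F|$.
Subtracting \eqref{H2} from \eqref{H1} yields $\mathcal H\tilde u=h_{vv}(|\nabla F|^2-|\nabla f|^2)/2\le0$, because $h_{vv}<0$.
This proves the claim.

Let $\delta(x)$ be the distance from $x$ to $\partial D$.
We have $\min(f,1-f)\le\pr\{\chi_d^2\ge\delta(x)^2/t\}\le C\exp\{-\delta(x)^2/(4t)\}$.
By \eqref{Pbound} and \eqref{match},
\begin{equation}\label{decay}
0\le u(t,x)\le Ct^{-1/2}\exp\{-\delta(x)^2/(8t)\}.
\end{equation}
Fix $0<s<1$ and $\varepsilon>0$, and let $U(t,\cdot)=\phi_{t-s}*u(s,\cdot)$, with $U(s,\cdot)=u(s,\cdot)$.
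Suppose that $u-U-\varepsilon(t-s)$ is positive somewhere in $[s,1]\times\R^d$.
By continuity and \eqref{decay}, it attains its maximum at a point $(t_1,x_1)$ with $t_1>s$.
The function $\tilde u-U-\varepsilon(t-s)$ has a local maximum at the same point, relative to $t\le t_1$.
Thus $\mathcal H\tilde u\ge\varepsilon$ there, contrary to the claim.
Letting $\varepsilon\to0$, we conclude that
\begin{equation}\label{compare}
\Psi(D)=u(1,0)\le\int\phi_{1-s}(x)\,u(s,x)\dd x .
\end{equation}

\medskip\noindent\emph{Step 4: the limit $s\to0$.}
By \eqref{decay}, the part of this integral outside a fixed thin tubular neighbourhood of $\partial D$ tends to zero.
Inside the neighbourhood, write $x=y+s^{1/2}a\,\mathbf n(y)$ with $y\in\partial D$ and $a\in\R$.
Then $\mathrm dx=s^{1/2}\Theta_s(y,a)\dd a\dd S(y)$, where $\Theta_s$ is uniformly bounded and tends to one.
For fixed $(y,a)$, the indicator of $D_{s,x}$ converges almost everywhere to that of the half-space $\{z:\ip z{\mathbf n(y)}<-a\}$.
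By Step 2, $s^{1/2}u(s,x)\to\varphi(a)$.
By \eqref{decay}, $s^{1/2}u(s,x)\le Ce^{-a^2/8}$.
Dominated convergence shows that the right side of \eqref{compare} tends to
\[
\int_{\partial D}\phi(y)\dd S(y)\int_{\R}\varphi(a)\dd a=P(D).
\]
Hence $\Psi(D)\le P(D)$, as required.

\subsection*{Proof of Proposition \ref{converse}}
Sufficiency follows from Theorem \ref{main} by scaling.
For necessity, put $\ell_0=\log\pi$ and $\ell_v=\log(\phi_v*\pi)$, and let $Z\sim{\rm N}_d(0,I_d)$.
Inequality \eqref{stoch} implies $E_\theta J_v(X,\theta)\le d/2$.
By the scaled form of \eqref{T}, this means that
\begin{equation}\label{harnack}
E\ell_v(\theta+v^{1/2}Z)\le\ell_v(y)+|y-\theta|^2/(2v)\qquad\text{for all }y .
\end{equation}
The heat equation gives $\phi_v*\pi-\pi=\frac12\int_0^v\phi_t*\Delta\pi\dd t$.
The assumptions on $\ell_0$ then show that $(\ell_v-\ell_0)/v$ is uniformly bounded for small $v$, and that it converges locally uniformly to $\Delta\pi/(2\pi)$ as $v\to0$.
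Take $y=\theta-v\nabla\ell_0(\theta)$ in \eqref{harnack}.
The contributions of $\ell_v-\ell_0$ to the two sides cancel up to $o(v)$, and Taylor expansion gives
\[
\tfrac12v\,\Delta\ell_0(\theta)\le-\tfrac12v\,|\nabla\ell_0(\theta)|^2+o(v).
\]
Therefore $\Delta\pi/\pi=\Delta\ell_0+|\nabla\ell_0|^2\le0$.

\subsection*{Proof of Lemma \ref{column}}
Write $Y=(y\;\;Y_2)$, with $y$ the first column, and fix $Y_2$.
By the Schur complement formula, $\det(Y^\top Y+\Lambda)$ is a constant multiple of a positive quadratic function of $y$,
\[
f(y)=(y-y_0)^\top G(y-y_0)+f_0,\qquad G=I_n-Y_2(Y_2^\top Y_2+\Lambda_{22})^{-1}Y_2^\top .
\]
Here $f_0>0$ and $0\prec G\preceq I_n$, and at least $n-p+1=c+2$ eigenvalues of $G$ equal one.
Thus $|G(y-y_0)|^2\le f$ and $\tr\,G\ge c+2$, so
\[
\Delta f^{-c/2}=c\,f^{-c/2-2}\{(c+2)|G(y-y_0)|^2-f\,\tr\,G\}\le0 .
\]
The other columns are treated in the same way.

\subsection*{Proof of Theorem \ref{EM}}
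The even extension of $g$ is convex, with $g'(\sigma)=(\sigma-c/\sigma)_+$ for $\sigma>0$, and its convex conjugate is $g^*$.
By \cite{Lewis}, $\Phi(Y)=\sum_ig\{\sigma_i(Y)\}$ is then convex, its conjugate is $\sum_ig^*\{\sigma_i(M)\}$, and its gradient is obtained by applying $g'$ to the singular values.
Hence the stated region is $K(Y)$ for $m(Y)=\exp\{\Phi(Y)-\tr(Y^\top Y)/2\}$, and it contains the stated estimator.

We next show that
\[
2\log m(Y)=\inf_{\Lambda\succ0}\big[\tr\,\Lambda-pc-c\log\det\{(Y^\top Y+\Lambda)/c\}\big].
\]
In an eigenbasis of $Y^\top Y$, Hadamard's inequality reduces the infimum to diagonal $\Lambda$.
The $i$th scalar infimum is approached as $\Lambda_{ii}\to(c-\sigma_i^2)_+$, and it equals $2g(\sigma_i)-\sigma_i^2$, which proves the identity.
By Lemma \ref{column}, $m$ is thus an infimum of superharmonic functions.
Being continuous, it is superharmonic.
It decreases strictly along rays from the origin, so it is not constant on any ball.
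Theorem \ref{dominance} completes the proof.

\subsection*{Proof of Theorem \ref{prediction}}
Let $W=X+\Sigma(\Sigma+\widetilde\Sigma)^{-1}(\widetilde X-X)$.
Then $W\sim{\rm N}_d(\theta,\Sigma-\Gamma)$, and $X-W\sim{\rm N}_d(0,\Gamma)$ is independent of $W$.
After a linear change of coordinates, we may assume that $\Gamma=I_d$.
For fixed $x$, the map $\tilde x\mapsto w$ is an affine bijection whose Jacobian does not depend on $x$, and it sends \eqref{ellipsoid} onto $B(x,r)$.

Let $\pi_1$ be the convolution of $\pi$ with ${\rm N}_d(0,\Sigma-\Gamma)$.
As in Lemma \ref{basic}, $\pi_1$ is a smooth nonconstant superharmonic prior.
The predictive density of $W$ given $X=x$ is
\[
\phi(x-w)\pi_1(w)/m(x),\qquad m=\phi*\pi_1 .
\]
This is the posterior in the model $X\sim{\rm N}_d(w,I_d)$ with prior $\pi_1$.
Since Cram\'er transforms are affinely equivariant, the region in (i) is $\{\tilde x:w\in K(x)\}$.
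Given $W=w$, we have $X\sim{\rm N}_d(w,I_d)$, so (i) follows from Theorem \ref{dominance}.
The region of \cite{Hoff} inverts the Neyman--Pearson tests of this conditional distribution against $m$.
It is therefore $\{\tilde x:w\in C_{\pi_1}(x)\}$, and (ii) follows from Theorem \ref{exact}.

Finally, for a constant $c_0$ we have $-\log\hat p_{\rm I}(\tilde x\mid x)=c_0+|x-w|^2/2$ and
\[
-\log\hat p_\pi(\tilde x\mid x)=c_0+|x-w|^2/2+\ell(x)-\log\pi_1(w)\le c_0+J(x,w).
\]
The inequality uses $m\le\pi_1$ and \eqref{T} with $\inf T\le T(0)=\ell(w)$.
Theorem \ref{main}, applied conditionally on $W$, proves (iii).

\subsection*{Proof of Theorem \ref{lowrank}}
Let $m=m_{\SVS}$, let $Z$ be a standard normal $n\times p$ matrix, and put $H(Y)=E\ell(Y+\tau^{1/2}Z)-\ell(Y)$.
In \eqref{support}, take $u=\tau^{1/2}Z$, maximize over the region and take expectations.
The left side becomes $\tau^{1/2}E|Z|\,\omega\{K(Y)\}/2$, where $|Z|$ is the Frobenius norm, and the right side becomes $r^2+H(Y)$.
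Since $E|Z|\ge d/(d+1)^{1/2}$,
\begin{equation}\label{width}
\omega\{K(Y)\}/(2r)\le(1+1/d)^{1/2}\{1+H(Y)/r^2\}.
\end{equation}
By Lemma \ref{basic}, $H$ is Lipschitz with constant $2d^{1/2}$.
Gaussian concentration gives $\pr_M(H-E_MH>\varepsilon r^2)\le\exp(-\varepsilon^2\tau^2d/8)$.
In view of \eqref{width}, it remains to prove that $E_MH\le-\eta r^2$.

By orthogonal invariance, we may assume that the last $p-k$ columns of $M$ vanish.
Let $E_s$ denote expectation for $Y=M+s^{1/2}Z$, and let $\nabla_j$ and $\Delta_j$ act on the $j$th column $y_j$.
The derivative bounds in Lemma \ref{basic} justify the heat equation identity
\begin{equation}\label{EH}
E_MH=E_{1+\tau}\ell-E_1\ell=\frac12\int_1^{1+\tau}\sum_{j=1}^pE_s\Delta_j\ell\dd s .
\end{equation}
Since $m$ is superharmonic in each column, $\Delta_j\ell\le0$ for every $j$.

The prior is homogeneous of degree $-c$ in each column.
Thus, multiplying $y_j$ by $\lambda$ and the noise variance of that column by $\lambda^2$ multiplies the marginal by $\lambda^{-c}$.
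Differentiating at $\lambda=1$ and using the heat equation, we obtain $\ip{y_j}{\nabla_jm}+\Delta_jm=-cm$, that is,
\begin{equation}\label{euler}
\ip{y_j}{\nabla_j\ell}+\Delta_j\ell+|\nabla_j\ell|^2=-c .
\end{equation}
Fix $j>k$ and $s\ge1$, and put $\mu=-E_s\Delta_j\ell/n\ge0$.
Since $y_j\sim{\rm N}_n(0,sI_n)$, Stein's identity gives $E_s\ip{y_j}{\nabla_j\ell}=-sn\mu$.
The Cauchy--Schwarz inequality then gives $E_s|\nabla_j\ell|^2\ge sn\mu^2$.
Taking expectations in \eqref{euler}, we find that
\[
(1-\mu)(1-s\mu)\le1-c/n=(p+1)/n .
\]
If $s\mu<1$, the left side is at least $(1-s\mu)^2$.
Hence $s\mu\ge1-\{(p+1)/n\}^{1/2}$ in all cases.
Substitution in \eqref{EH} yields
\[
E_MH\le-\frac{n(p-k)}2\bigg\{1-\Big(\frac{p+1}n\Big)^{1/2}\bigg\}\log(1+\tau)=-\eta r^2 .
\]

\end{document}
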